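\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\IC}{\mathbb C}
\newcommand{\IP}{\mathbb P}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\ko}{\mathcal O}
\newcommand{\ki}{\mathcal I}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}

\title{$5L$ is very ample on Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Fujita's very ampleness conjecture for smooth complex projective threefolds with numerically trivial canonical class. On a Calabi--Yau threefold, where we also allow canonical singularities, this means that $mL$ is very ample for every ample line bundle $L$ and every $m\geq5$. The bound is optimal.

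The main step is to show that the section ring of $L$ on a Calabi--Yau threefold is generated in degree at most five.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $L$ be an ample line bundle on a smooth complex projective variety $X$ of dimension $n$. Fujita \cite{Fujita87} conjectured that $K_X+mL$ is base-point-free for $m\geq n+1$ and very ample for $m\geq n+2$. For surfaces both statements follow from Reider's theorem \cite{Reider88}. Freeness on threefolds is due to Ein and Lazarsfeld \cite{EL93}, and a proof in all dimensions has recently been announced \cite{OpenAI26}. Very ampleness has remained open in dimension three, even when $K_X$ is trivial.

By a \emph{Calabi--Yau threefold} we mean a normal projective threefold $X$ with canonical singularities, $K_X\sim0$ and $H^1(X,\ko_X)=0$. Oguiso and Peternell showed that on such a threefold $|5L|$ is birational and $10L$ is very ample \cite{Oguiso91,OP95}. For smooth $X$, Gallego and Purnaprajna proved that $mL$ is very ample and projectively normal for $m\geq8$, and for $m\geq6$ if $L^3>1$ \cite{GP98}. Jie Liu proved that $4L$ is base-point-free also in the singular case \cite{Liu20}.

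We show that very ampleness holds at the bound predicted by Fujita.

\begin{mainthm}\label{thm: A}
Let $L$ be an ample line bundle on a complex projective threefold $X$. Assume that
\begin{enumerate}
\item $X$ is a Calabi--Yau threefold with at most canonical singularities, or
\item $X$ is smooth and $K_X$ is numerically trivial.
\end{enumerate}
Then $K_X+mL$ is very ample for every $m\geq5$. In case $(i)$ the ring $R(X,L)=\bigoplus_{a\geq0}H^0(X,aL)$ is generated in degree at most five.
\end{mainthm}

Irregular threefolds can be handled by the continuous global generation of Pareschi and Popa \cite{PP03}, so the essential case is $(i)$. As in \cite{Liu20}, we use Kawamata's theorem \cite{Kaw00} that a general $S\in|L|$ is a Gorenstein stable surface with $K_S=L|_S$. Wenfei Liu and Rollenske proved that $mK_S$ is very ample for $m\geq5$ \cite{LR26}, which takes care of subschemes meeting $S$. This does not suffice on $X\setminus S$: the surface $S$ may be the only member of $|L|$. What is needed there is a bound on the generators of the canonical ring of $S$.

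\begin{mainthm}\label{thm: B}
Let $S$ be a Gorenstein stable surface with $H^1(S,\ko_S)=0$. If $K_S^2\leq2$, assume in addition that $H^1(S,\tau)=0$ for every torsion line bundle $\tau$. Then $R(S,K_S)$ is generated in degree at most five.
\end{mainthm}

The additional assumption is automatic for the surfaces we need (Lemma~\ref{lem: torsion}). For smooth surfaces of general type, bounds of this kind were obtained by Ciliberto and Mendes Lopes by restriction to curves \cite{Cil83,ML97}. We also restrict to a bicanonical curve, which may be reducible and nonreduced. We prove that it is numerically $3$-connected and then study the algebra of functions on a canonical divisor of the curve which preserve the restricted canonical ring. This step is related to Noether's theorem for $3$-connected curves, for which see \cite{FT14}.

The number five is optimal in both theorems. A general hypersurface of degree ten in $\IP(1,1,1,2,5)$ is a smooth Calabi--Yau threefold, and for $L=\ko(1)$ the map given by $|4L|$ has degree two. Its section ring needs a generator of degree five, and so does the canonical ring of a general $S\in|L|$. We do not address the projective normality of the embeddings.

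\section{Preliminaries}
We work over $\IC$ and often write line bundles additively.

\subsection{Gorenstein stable surfaces}\label{sec: stable}
A \emph{Gorenstein stable surface} is a connected projective surface $S$ with semi-log-canonical (slc) singularities such that $K=K_S$ is an ample Cartier divisor. It is Cohen--Macaulay, hence connected in codimension one. We write $p_g=h^0(S,K)$. Let $\pi\colon\bar S\to S$ be the normalisation and let $D\subset S$ and $\bar D\subset\bar S$ be the conductor curves, so that $\pi^*K=K_{\bar S}+\bar D$. A local function on $\bar S$ descends to $S$ if and only if its restriction to $\bar D$ descends to $D$.

By the classification in \cite[Theorem~4.21]{KSB88}, a point of $S$ which is not an slc centre is a smooth point, a rational double point, a normal crossing point or a pinch point. Over points of the last two types $\bar S$, $\bar D$ and $D$ are smooth and $\bar D\to D$ is a double cover.

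We use the following known results.

\begin{thm}\label{thm: known}
Let $S$ be a Gorenstein stable surface.
\begin{enumerate}
\item $|4K|$ is base-point-free \cite[Theorem~24]{LR14}.
\item $mK$ is very ample for $m\geq5$, and $|3K|$ is base-point-free if $K^2\geq2$ \cite{LR26}.
\item If $K^2=1$ and $p_g>0$, then $R(S,K)$ has generators of degrees $1,1,2,5$ or of degrees $1,2,2,3,3$ \cite[Theorem~3.3]{FPR17}.
\end{enumerate}
\end{thm}

\subsection{slc strata and vanishing}
An \emph{slc stratum} of a projective slc pair $(S,\Delta)$ is an irreducible component of $S$ or an slc centre, that is, the image of a log canonical centre of the normalised pair. There are finitely many strata, the intersection of two strata is a union of strata, and minimal strata are normal; see \cite[Theorem~1.2]{Fujino14} and \cite[Theorem~6.3.11]{Fujino17}. If $N$ is Cartier and $N-(K_S+\Delta)$ is ample, then by \cite[Theorems~1.7 and~1.11]{Fujino14}
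\begin{equation}\label{eq: vanishing}
H^i(S,N)=0\ \text{ for } i>0,\qquad H^0(S,N)\to H^0(W,N)\ \text{ is surjective}
\end{equation}
for every reduced union of strata $W$.

Let $S$ be a Gorenstein stable surface with $H^1(S,\ko_S)=0$. Then \eqref{eq: vanishing}, Serre duality and Riemann--Roch give
\begin{equation}\label{eq: RR}
H^1(S,aK)=0\ \text{ for all } a\in\IZ,\qquad h^0(S,2K)=1+p_g+K^2\geq2.
\end{equation}
The numerically trivial line bundles form a group scheme of finite type with tangent space $H^1(S,\ko_S)=0$. So there are finitely many of them, and all are torsion.

\subsection{Curves and connectedness}\label{sec: curves}
A \emph{curve} is a nonempty projective Cohen--Macaulay scheme of pure dimension one. A \emph{subcurve} is a closed subscheme which is a curve. For a subcurve $B$ of a Gorenstein curve $C$ put
\[
t(B)=\deg(\omega_C|_B)+2\chi(\ko_B).
\]
Our curves lie on a surface which is smooth at their generic points, so subcurves correspond to subcycles and are generically Gorenstein. Such a curve $C$ is \emph{$k$-connected} if $t(B)\geq k$ for all subcurves $B\neq C$. If $C\not\cong\IP^1$ is $2$-connected, then $\omega_C$ is globally generated \cite[Theorem~3.3]{CFHR}.

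\section{Bicanonical curves}\label{sec: bicanonical}
In this section and the next, $S$ satisfies the assumptions of Theorem~\ref{thm: B}. In view of Theorem~\ref{thm: known}$(iii)$ we also assume that $p_g=0$ if $K^2=1$. Let $C\in|2K|$ be a general member.

\subsection{Singularities}
The following argument is modelled on those of Ambro and Kawamata \cite{Ambro99,Kaw00}.

\begin{lem}\label{lem: slc}
$C$ contains no slc stratum of $S$, and the pair $(S,\frac12C)$ is slc.
\end{lem}
\begin{proof}
Let $(S,\Delta)$ be slc with $\Delta\sim_\IQ\gamma K$ and $0\leq\gamma<1$. We claim that $\Bs|2K|$ contains no stratum of $(S,\Delta)$. By \eqref{eq: vanishing} it is enough to show $H^0(W,2K)\neq0$ for every minimal stratum $W$.

This is clear if $W$ is a point. If $W$ is a surface, then it meets no other component, so $W=S$ and we use \eqref{eq: RR}. If $W$ is a curve, then it is smooth and is dominated by a boundary component of coefficient one on $\bar S$. Adjunction on the normalisation of that component and the Hurwitz formula give $2g(W)-2\leq(1+\gamma)K\cdot W<2K\cdot W$. Hence $\chi(W,2K)>K\cdot W>0$, which proves the claim.

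Taking $\Delta=0$ gives the first assertion. So $C$ is a Cartier divisor, and the largest $c$ for which $(S,cC)$ is slc is a positive rational number. Suppose $c<\frac12$. Then $(S,cC)$ has an slc centre along which $(S,C)$ is not slc. By Bertini's theorem this centre lies in $\Bs|2K|$, contrary to the claim.
\end{proof}

Thus $C$ is a Gorenstein curve with $\omega_C=\ko_C(3K)$, and its components have multiplicity at most two. By \eqref{eq: RR} the maps $H^0(S,aK)\to H^0(C,aK)$ are surjective for all $a\in\IZ$. In particular $h^0(\ko_C)=1$, and $H^0(C,aK)=0$ for $a<0$. Since $\dim|2K|\geq1$, the support of $C$ is not contained in any curve fixed in advance.

Let $F$ be the reduced union of the components of multiplicity two. It lies in $\Bs|2K|$, and its components are slc centres of $(S,\frac12C)$. So for every union $F_1$ of components of $F$, \eqref{eq: vanishing} shows that
\begin{equation}\label{eq: F}
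H^0(S,aK)\to H^0(F_1,aK)\quad\text{is surjective for } a\geq3.
\end{equation}

\subsection{Connectedness}
The aim of this subsection is the following.

\begin{prop}\label{prop: connected}
The curve $C$ is $3$-connected.
\end{prop}

We first determine the subcurves which could violate this.

\begin{lem}\label{lem: exceptional}
Let $B\neq C$ be a subcurve with $t(B)\leq2$. Then $K^2\leq2$ and $B$ is a Cartier divisor in $|K+\tau|$ for some torsion line bundle $\tau$.
\end{lem}
\begin{proof}
\emph{Step 1: a formula for $t(B)$.}
We compute on a resolution, in the spirit of \cite{CFHR,LR14}. Let $\bar B\subset\bar S$ be the strict transform of $B$. Let $Y=\bigsqcup Y_i\to\bar S$ be the minimal resolution, with $Y_i$ lying over the component $S_i$ of $S$, and let $H_i$ be the pullback of $K$ to $Y_i$. By Lemma~\ref{lem: slc}, the local description of Section~\ref{sec: stable} applies at all points of $C$.

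The pullback of a reflexive module on a rational double point is locally free modulo torsion, and its direct image is the original module \cite{AV85}. Being globally generated, it has no higher direct image. Hence $\ki_{\bar B}\ko_Y=\ko_Y(-\hat B)$ for an effective divisor $\hat B=\sum\hat B_i$, and $\chi(\ko_{\hat B})=\chi(\ko_{\bar B})$.

Let $b=\bar B|_{\bar D}$ and let $b'$ be the smallest divisor on $D$ with $\pi^*b'\geq b$. We have $\ki_B=\ko_S\cap\pi_*\ki_{\bar B}$. So $\ko_B\to\pi_*\ko_{\bar B}$ is injective and has the same cokernel as $\ko_D\to\pi_*\ko_b$, whose image is $\ko_{b'}$. This gives
\[
\chi(\ko_B)=\chi(\ko_{\hat B})-\deg b+\deg b'.
\]
Put $v_i=H_i^2$ and $\delta_i=H_i\cdot\hat B_i$, so that $0\leq\delta_i\leq2v_i$. Adjunction on $Y$ reads $-2\chi(\ko_{\hat B})=\sum\delta_i-\deg b+\hat B^2$. Therefore
\begin{equation}\label{eq: t}
t(B)=\sum_i(2\delta_i-\hat B_i^2)+\mu,\qquad \mu=\deg(\pi^*b'-b)\geq0.
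\end{equation}
By the Hodge index theorem,
\begin{equation}\label{eq: Hodge}
2\delta_i-\hat B_i^2\geq\frac{\delta_i(2v_i-\delta_i)}{v_i},
\end{equation}
with equality if and only if $\hat B_i\equiv(\delta_i/v_i)H_i$. Equality holds if $\delta_i\in\{0,2v_i\}$, since then $\hat B_i$ is zero or the pullback of $C$. Call $i$ \emph{split} if $0<\delta_i<2v_i$. A split index contributes at least $2-1/v_i\geq1$ to \eqref{eq: t}. Note also that $t(B)\equiv\sum\delta_i\pmod2$ by the definition of $t$.

\emph{Step 2: $\hat B_i\equiv H_i$ for all $i$.}
Suppose there is a split index. Since $t(B)\leq2$, there are three possibilities:
\begin{itemize}
\item there are two split indices, both with $v_i=\delta_i=1$;
\item there is one, and $\delta_i$ is odd; then $t(B)=1$, so $v_i=\delta_i=1$;
\item there is one, and $\delta_i$ is even; it contributes at least $4-4/v_i$, so $v_i=\delta_i=2$.
\end{itemize}
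In each case $\mu=0$ and equality holds in \eqref{eq: Hodge}. So, whether or not there is a split index, $\hat B_i\equiv\epsilon_iH_i$ with $\epsilon_i\in\{0,1,2\}$, and $\epsilon_i=1$ exactly for split $i$.

A normal crossing point, at whose preimages $b$ has multiplicities $b_1$ and $b_2$, contributes $|b_1-b_2|$ to $\mu$. Hence a component $D_0\subset D$ along which two different components $S_i$, $S_j$ meet contributes at least $|\epsilon_i-\epsilon_j|\,K\cdot D_0$. If there is a split index, then $\mu=0$ and connectedness in codimension one force $\epsilon_i=1$ for all $i$. The list above then gives $K^2\leq2$.

Suppose there is no split index. Write $S=S'\cup S''$ according to whether $\epsilon_i=2$ or $\epsilon_i=0$; both parts are nonempty. Let $d>0$ be the $K$-degree of the curve along which they meet, so that $t(B)=\mu\geq2d$. A general $\Gamma\in|5K|$ is a nodal curve with $\omega_\Gamma=\ko_\Gamma(6K)$, and $\Gamma'=\Gamma\cap S'$ meets the rest of $\Gamma$ in $5d$ nodes. Thus $6K\cdot\Gamma'=5d-2\chi(\ko_{\Gamma'})$. So $d$ is even and $t(B)\geq4$, a contradiction.

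\emph{Step 3: $B$ is Cartier.}
Over a rational double point, $\ko_Y(-\hat B)$ has degree zero on all exceptional curves. So a general local section of $\ki_{\bar B}$ generates it, and $\bar B$ is Cartier. At a point of $D$ we have $b=\pi^*b'$, because $\mu=0$. After multiplication by a unit, an equation of $\bar B$ therefore restricts on $\bar D$ to the pullback of an equation of $b'$. It then descends to an equation of $B$.

By Step 2 the line bundle $\tau=\ko_S(B-K)$ is numerically trivial, hence torsion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: connected}]
Assume the contrary. There are finitely many torsion line bundles. So by Lemma~\ref{lem: exceptional} we have $K^2\leq2$, and for some fixed $\tau$ the general bicanonical curve is a sum $B+B'$ with $B\in|K+\tau|$ and $B'\in|K-\tau|$.

Put $\epsilon=1$ if $\tau$ is trivial and $\epsilon=0$ otherwise. Since $H^1(S,\pm\tau)=0$ by assumption, $h^0(S,K\pm\tau)=1+p_g-\epsilon$. Comparing dimensions gives $p_g+K^2\leq2(p_g-\epsilon)$, that is,
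\begin{equation}\label{eq: pg}
p_g\geq K^2+2\epsilon.
\end{equation}
This excludes $K^2=1$, where $p_g=0$. So $K^2=K\cdot B=2$, and the restriction sequences for $B$ give
\[
h^0(B,K)=p_g-\epsilon,\qquad h^0(B,2K)=2+\epsilon.
\]

We claim that a nonzero $x\in H^0(B,K)$ is not a zero divisor. Otherwise its annihilator defines a subcurve $B_1\subset B$ with $K\cdot B_1=1$, which is necessarily integral. As $\omega_B=\ko_B(2K+\tau)$, duality gives
\[
0\neq x\in\Hom(\ko_{B_1},\ko_B(K))=H^0(B_1,\omega_{B_1}(-K-\tau)).
\]
Hence $\chi(\ko_{B_1})\leq\chi(\omega_{B_1})-1=-\chi(\ko_{B_1})-1$, so $t(B_1)=3+2\chi(\ko_{B_1})\leq2$. Lemma~\ref{lem: exceptional} would then give $K\cdot B_1=2$, which is absurd.

By the claim, Hopf's lemma on bilinear maps without zero divisors applies and gives $h^0(B,2K)\geq2h^0(B,K)-1$. With \eqref{eq: pg} we get $2+\epsilon\geq3+2\epsilon$, a contradiction.
\end{proof}

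\begin{cor}\label{cor: h1}
The bundle $\omega_C$ is globally generated, and every subcurve $B\neq C$ satisfies $2h^1(\ko_B)<3K\cdot B$.
\end{cor}
\begin{proof}
The first statement follows from Section~\ref{sec: curves}. For the second we use induction on $K\cdot B$. If $h^0(\ko_B)=1$, then $3K\cdot B-2h^1(\ko_B)=t(B)-2>0$.

Otherwise the finite-dimensional algebra $H^0(\ko_B)$ contains a zero divisor $u\neq0$. Then $u\ko_B\cong\ko_{B_1}$ for a subcurve $B_1$, and $\ko_B/u\ko_B$ is an extension of $\ko_{B_2}$ by a sheaf of finite length for a subcurve $B_2$. We have $K\cdot B=K\cdot B_1+K\cdot B_2$ and $h^1(\ko_B)\leq h^1(\ko_{B_1})+h^1(\ko_{B_2})$, so the induction hypothesis applies.
\end{proof}

\section{The canonical ring}\label{sec: ring}
\subsection{Restriction to a finite scheme}\label{sec: finite}
Let $V=H^0(C,\omega_C)$ and let $\varphi$ be the finite morphism on $C$ defined by $V$. Let $f\in V$ be general, with zero scheme $Z$ of length $6K^2$. By Bertini's theorem $S$ and $C_{\rm red}$ are smooth along $Z$, and $f$ has simple zeros on $C_{\rm red}$. So $\ko_{Z,x}\cong\IC[y]/(y^2)$ if $x\in F$, and $Z$ is reduced at its other points.

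For $a\in\IZ$ let $A_a\subset H^0(Z,aK)$ be the image of $H^0(C,aK)$. Then $A=\bigoplus A_a$ is the quotient of $R(S,K)$ by an element of degree two and an element of degree three. In this section we prove the following.

\begin{thm}\label{thm: generation}
The ring $A$ is generated in degree at most five.
\end{thm}

By adjunction $\omega_Z=\ko_Z(6K)$. The residue map $\Res\colon H^0(Z,6K)\to H^1(C,\omega_C)=\IC$ induces perfect pairings between $H^0(Z,aK)$ and $H^0(Z,(6-a)K)$. Since $A_a$ is the kernel of
\[
H^0(Z,aK)\to H^1(C,(a-3)K)=H^0(C,(6-a)K)^*,
\]
we have the usual Gorenstein duality (compare \cite{EP00})
\begin{equation}\label{eq: duality}
A_a^\perp=A_{6-a}.
\end{equation}
In particular $A_3$ has half the dimension of $H^0(Z,3K)$. Together with \eqref{eq: RR} this gives
\begin{equation}\label{eq: dims}
\dim A_0=1,\quad\dim A_1=p_g,\quad\dim A_2=p_g+K^2,\quad\dim A_3=3K^2.
\end{equation}
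Moreover $A_a=0$ for $a<0$, and the elements of $A_3$ have no common zero.

Suppose that $A$ needs a generator of degree $d$. Then some $\eta\in H^0(Z,(6-d)K)$ is orthogonal to all products $A_aA_{d-a}$ with $0<a<d$, but not to $A_d$. By \eqref{eq: duality} this means
\begin{equation}\label{eq: eta}
\eta\notin A_{6-d},\qquad \eta A_a\subset A_{a+6-d}\quad\text{for } 0<a<d.
\end{equation}
We will show that there is no such $\eta$ for $d\geq6$.

The generality of $f$ is used as follows. For reduced irreducible components $B$, $B'$ of $C$, possibly equal, the sets
\begin{gather*}
\{(x,f)\in B\times V\mid f(x)=0\},\\
\{(x,x',f)\in B\times B'\times V\mid\varphi(x)\neq\varphi(x'),\ f(x)=f(x')=0\}
\end{gather*}
are vector bundles over irreducible varieties. Hence they are irreducible, of dimension $\dim V$. A constructible subset of either of them is nowhere dense or has nowhere dense complement. So for general $f$:
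\begin{itemize}
\item[(G1)] a constructible condition on $(x,f)$ holds for all $x\in B\cap Z$ or for none;
\item[(G2)] a constructible condition on $(x,x',f)$ holds for all pairs $x\in B\cap Z$, $x'\in B'\cap Z$ with $\varphi(x)\neq\varphi(x')$ or for none.
\end{itemize}
We apply this to finitely many conditions. All of them are rank conditions on linear maps built from the $A_a$ and evaluation at points, so they are constructible.

\subsection{Generators of degree at least seven}
\begin{lem}\label{lem: nilpotent}
Let $e\geq0$, and let $\eta\in H^0(Z,-eK)$ vanish on $Z_{\rm red}$ and satisfy $\eta A_3\subset A_{3-e}$. Then $\eta=0$.
\end{lem}
\begin{proof}
For $e>3$ we have $\eta A_3=0$ and the statement is clear. Let $e\leq3$ and suppose that the vector space of such $\eta$ is nonzero. By (G1), the support of a general element $\eta$ is $Z_1=Z\cap F_1$ for a nonempty union $F_1$ of components of $F$. Put $\delta=K\cdot F_1$, so that $Z_1$ consists of $3\delta$ reduced points.

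At each of these points $\eta$ generates the socle of $\ko_Z(-eK)$. Hence $(u,v)\mapsto\Res(\eta uv)$ induces a perfect pairing between $H^0(Z_1,3K)$ and $H^0(Z_1,(3+e)K)$. By \eqref{eq: duality} the images of $A_3$ and $A_{3+e}$ are orthogonal, so their codimensions add up to at least $3\delta$.

On the other hand, by \eqref{eq: F} these codimensions are at most $h^1(\ko_{F_1})$ and $h^1(F_1,eK)$. Subtracting $e\delta$ smooth points from $eK|_{F_1}$ so as to reach multidegree zero, we see that $h^0(F_1,eK)\leq e\delta+h^0(\ko_{F_1})$. By Riemann--Roch, $h^1(F_1,eK)\leq h^1(\ko_{F_1})$. Thus $3\delta\leq2h^1(\ko_{F_1})$, contrary to Corollary~\ref{cor: h1}.
\end{proof}

\begin{lem}\label{lem: seven}
The ring $A$ needs no generator of degree $d\geq7$.
\end{lem}
\begin{proof}
Let $\eta$ satisfy \eqref{eq: eta} and put $e=d-6\geq1$. Then $\eta A_e\subset A_0=\IC$. If $\eta A_e\neq0$, then $\eta$ vanishes nowhere, and repeated multiplication by $\eta$ embeds $A_3$ into some $A_j$ with $j\leq0$. This contradicts \eqref{eq: dims}.

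So $\eta A_e=0$, and \eqref{eq: eta} gives $\eta^3A_3=0$. Therefore $\eta$ vanishes on $Z_{\rm red}$. By Lemma~\ref{lem: nilpotent} it is zero, contrary to \eqref{eq: eta}.
\end{proof}

\subsection{Generators of degree six}
Consider the algebra
\[
\Lambda=\{\eta\in H^0(\ko_Z)\mid\eta A_3\subset A_3\}.
\]
It is reduced by Lemma~\ref{lem: nilpotent}. So it is spanned by the characteristic functions of the parts of a partition of $Z$.

Call a subcurve $B\subset C$ \emph{full} if each of its components has the same multiplicity in $B$ as in $C$. In this case $Z_B=Z\cap B$ is open and closed in $Z$, and we extend sections on $Z_B$ by zero to $Z$.

\begin{lem}\label{lem: full}
If $B$ is full and the characteristic function of $Z_B$ lies in $\Lambda$, then $B=C$.
\end{lem}
\begin{proof}
We may take $B$ minimal with this property. Note that $A_3|_{Z_B}\subset A_3$. Let $V_B$ be the image of $V$ in $H^0(B,3K)$, and for $k\geq0$ put
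\[
N_k=\{w\in H^0(B,-3kK)\mid wf^{k+1}\in V_B\}.
\]
The kernel of the surjection $V_B\to A_3|_{Z_B}$ is $fN_0$. We will show that $N_0=\IC$.

We first claim that
\begin{equation}\label{eq: derivative}
wg^k|_{Z_B}\in\Lambda\qquad\text{for all } w\in N_k \text{ and } g\in V.
\end{equation}
There are finitely many full subcurves, and $H^0(B,-3kK)=0$ for $k\gg0$ because $B$ is Cohen--Macaulay. As $f$ is general, the spaces $N_k$ therefore form vector bundles over a neighbourhood of $f$ in $V$. So $w$ extends to a power series $w(t)=w+w_1t+\cdots$ with $w(t)(f+tg)^{k+1}\in V_B[[t]]$. The coefficient of $t^{k+1}$ is congruent to $wg^{k+1}$ modulo $f$. Hence $wg^{k+1}|_{Z_B}\in A_3$ for all $g\in V$. Polarising, we get $wg^kg'|_{Z_B}\in A_3$ for all $g,g'\in V$, which is \eqref{eq: derivative}.

Let $k\geq1$ and $w\in N_k$. Then $w$ vanishes on $B_{\rm red}$, since $K$ is ample. As $\Lambda$ is reduced and $V$ has no base points, \eqref{eq: derivative} gives $w|_{Z_B}=0$. Thus $N_k=fN_{k+1}$, and by descending induction $N_k=0$ for all $k\geq1$.

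Now let $u\in N_0$. Then $u|_{Z_B}\in\Lambda$, and $u$ is constant on each reduced component of $B$. So the level sets of $u|_{Z_B}$ have the form $Z_{B_1}$ with $B_1\subset B$ full, and their characteristic functions lie in $\Lambda$. By minimality $u|_{Z_B}$ is a constant $c$, and $u-c\in fN_1=0$. This proves $N_0=\IC$.

Suppose that $B\neq C$, and let $B'$ be the complementary full subcurve. By duality the kernel of $V\to V_B$ is $H^0(\omega_{B'})$, of dimension $h^1(\ko_{B'})$. Since $\dim V-1=3K^2=\frac32K\cdot C$, we obtain
\[
\dim A_3|_{Z_B}=\dim V_B-1=\tfrac32K\cdot B+\tfrac32K\cdot B'-h^1(\ko_{B'})>\tfrac32K\cdot B
\]
by Corollary~\ref{cor: h1}. But by \eqref{eq: duality}, $A_3|_{Z_B}$ is isotropic for a nondegenerate form on $H^0(Z_B,3K)$, which has dimension $3K\cdot B$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: generation}]
By Lemma~\ref{lem: seven} and \eqref{eq: eta}, it remains to show that the subalgebra
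\[
\Lambda'=\{\eta\in\Lambda\mid\eta A_1\subset A_1,\ \eta A_2\subset A_2\}
\]
consists of the constants. It corresponds to a partition $Z=Z_1\sqcup\dots\sqcup Z_r$ such that
\begin{equation}\label{eq: sum}
A_a=\bigoplus_{j=1}^rA_a|_{Z_j}\qquad\text{for } a=1,2,3.
\end{equation}
Assume $r\geq2$. The case $a=3$ shows that $V$ separates points in different parts. So every $Z_j$ is a union of fibres of $\varphi|_Z$, where we regard fibres as open and closed subschemes of $Z$.

\emph{Every $Z_j$ is a single fibre.} Suppose that $\varphi(Z_j)$ has at least two points. Let $x\in Z_j$ lie on the component $B$, and choose $x'\in Z_j$ with $\varphi(x')\neq\varphi(x)$. Apply (G2) to the condition that two points lie in the same part. It shows that every point of $B\cap Z$ with image different from $\varphi(x')$ lies in $Z_j$. The points with image $\varphi(x')$ lie in $Z_j$ as well. Hence $Z_j$ is cut out by a full subcurve, and $Z_j=Z$ by Lemma~\ref{lem: full}. This contradicts $r\geq2$.

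\emph{The curve $\varphi(C)$ is irreducible and $C$ is reduced.} The components of $C$ lying over one component of $\varphi(C)$ form a full subcurve $B$, and $Z_B$ is a union of fibres. So $B=C$ by Lemma~\ref{lem: full}, and $\varphi(C)$ is irreducible.

Suppose $F\neq\emptyset$. If $K^2=1$, then $K\cdot C=2$ gives $C=2F$, so $C$ is supported in $\Bs|2K|$. If $K^2\geq2$, then by Theorem~\ref{thm: known}$(ii)$ the map $\varphi$ is the restriction of the finite tricanonical morphism $\psi$ of $S$. We have $\psi(C)=\psi(F)$, so $C$ is supported in $\psi^{-1}(\psi(\Bs|2K|))$. In both cases the general bicanonical curve would be supported on a fixed curve, which is impossible.

\emph{Conclusion.} Each $Z_j$ is now a reduced fibre, so $\dim A_3|_{Z_j}=1$. Thus $r=3K^2$ by \eqref{eq: dims} and \eqref{eq: sum}. Any component of $C$ maps onto $\varphi(C)$ and so meets all the $Z_j$. By (G1), for $a=1,2$ the dimension of $A_a|_{Z_j}$ is therefore independent of $j$. It follows that $3K^2$ divides $\dim A_2-\dim A_1=K^2$, which is absurd.
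\end{proof}

\section{The irregular case}\label{sec: irregular}
Let $X$ be a projective threefold with Gorenstein canonical singularities, $K_X\equiv0$ and $q=h^1(\ko_X)>0$. By \cite[Theorems~8.2 and~8.3]{Kaw85}, $K_X$ is torsion and the Albanese map $\alpha\colon X\to T$ is a fibre bundle over an abelian variety of dimension $q$, with connected fibre $\Phi$, which becomes trivial after an isogeny. Let $L$ be ample on $X$.

\begin{lem}\label{lem: ratio}
We have $\frac16L^3\leq\chi(X,L)\leq\frac12L^3$, and in particular $L^3\geq2$. If $K_X\sim0$ and $\chi(X,L)=\frac12L^3$, then $\Phi$ is a K3 surface with at most rational double points and $(L|_\Phi)^2=2$.
\end{lem}
\begin{proof}
The ratio $\chi(X,L)/L^3$ is invariant under finite \'etale covers. So we may assume $X=\Phi\times T$ with $K_\Phi\sim0$; this does not change $\Phi$ if $K_X\sim0$. Either $X$ is abelian and the ratio is $\frac16$, or $\Phi$ is a K3 surface with at most rational double points and $T$ is an elliptic curve. In the second case $L=L_\Phi\boxtimes L_T$, because $H^1(\ko_\Phi)=0$. Hence
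\[
\frac{\chi(X,L)}{L^3}=\frac{(2+\frac12L_\Phi^2)\deg L_T}{3L_\Phi^2\deg L_T}=\frac16+\frac{2}{3L_\Phi^2},
\]
and $L_\Phi^2$ is a positive even integer.
\end{proof}

\begin{prop}\label{prop: irregular}
If $X$ is smooth, then every line bundle $N\equiv mL$ with $m\geq5$ is very ample.
\end{prop}
\begin{proof}
Write $N=N_1+N_2$ with $N_2=2L$, and fix $x\in X$. We identify elements $P\in\Pic^0(T)$ with their pullbacks to $X$.

By \cite[Theorem~3.1]{Kaw97}, $K_X+M$ is globally generated if $M$ is ample, $M^3>27$, and $M^k\cdot W\geq3^k$ for all subvarieties $W$ of dimension $k=1,2$. Since $L^3\geq2$, every $N_1\otimes P$ is globally generated. Together with Kodaira vanishing on $X$ and on the fibres, this gives
\[
H^i(T,\alpha_*(\ki_x\otimes N_1)\otimes P)=H^i(T,\alpha_*N_2\otimes P)=0\qquad\text{for all } i>0 \text{ and all } P.
\]
By \cite[Proposition~2.13]{PP03}, a coherent sheaf $\mathcal G$ with this vanishing property is continuously globally generated. That is, $\bigoplus_{P\in U}H^0(\mathcal G\otimes P)\otimes P^{-1}\to\mathcal G$ is surjective for every nonempty open $U\subset\Pic^0(T)$.

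On the fibres of $\alpha$, the bundle $N_1$ is very ample and $N_2$ is globally generated. This is clear if $\dim\Phi\leq1$. If $\Phi$ is a surface, it follows from \cite[Theorem~1]{Reider88}, because $K_\Phi\equiv0$ and $(L|_\Phi)^2\geq2$. By cohomology and base change, $N_1$ is $\alpha$-very ample and $N_2$ is $\alpha$-generated. So $\ki_x\otimes N_1$ and $N_2$ are quotients of the pullbacks of their direct images, and they are continuously globally generated in the same sense.

Let $y\in X$. The set $U$ of those $P$ for which $N_2\otimes P^{-1}$ has a section not vanishing at $y$ is nonempty. It is open because $h^0(N_2\otimes P^{-1})$ is constant. The products of sections of $\ki_x\otimes N_1\otimes P$ and of $N_2\otimes P^{-1}$, for $P\in U$, generate $\ki_x\otimes N$ at $y$. Thus $\ki_x\otimes N$ is globally generated for every $x$, so $N$ is very ample.
\end{proof}

\section{Proofs of the main results}
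\subsection{Proof of Theorem~\ref{thm: B}}
If $K^2=1$ and $p_g>0$, use Theorem~\ref{thm: known}$(iii)$. Otherwise Theorem~\ref{thm: generation} says that the quotient of $R(S,K)$ by two elements of degrees two and three is generated in degree at most five. Hence so is $R(S,K)$.\qed

\subsection{Reduction to a surface}
Let $X$ be a Calabi--Yau threefold and $L$ an ample line bundle. By \cite[Propositions~4.1 and~4.2]{Kaw00}, $|L|$ is nonempty and $(X,S)$ is log canonical for general $S\in|L|$. Hence $S$ is a Gorenstein stable surface with $K_S=L|_S$ and $K_S^2=L^3$. Kawamata--Viehweg vanishing and Serre duality give $H^1(X,aL)=H^2(X,aL)=0$ for all $a\in\IZ$, so $H^1(S,\ko_S)=0$. We check the remaining assumption of Theorem~\ref{thm: B}.

\begin{lem}\label{lem: torsion}
If $L^3\leq2$, then $H^1(S,\tau)=0$ for every torsion line bundle $\tau$ on $S$.
\end{lem}
\begin{proof}
Suppose $H^1(S,\tau)\neq0$, and let $n\geq2$ be the order of $\tau$. Let $\tilde S\to S$ be the associated connected \'etale cover, with group $G=\IZ/n$. Then $H^1(\ko_{\tilde S})\neq0$.

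Since $X$ is Cohen--Macaulay of dimension three, $(X,S)$ satisfies Grothendieck's effective Lefschetz condition. Therefore the cover extends to an \'etale $G$-cover of an open neighbourhood of $S$ \cite[Expos\'e~X, \S2]{SGA2}. The complement of this neighbourhood is finite, because $S$ is ample. Normalising $X$ in the cover gives a $G$-cover $\tilde X\to X$ which is \'etale in codimension one. So $K_{\tilde X}\sim0$ and $\tilde X$ has canonical singularities.

Let $\tilde L$ be the pullback of $L$. The restriction sequence for $\tilde S\in|\tilde L|$ gives $H^1(\ko_{\tilde X})=H^1(\ko_{\tilde S})\neq0$ and, with Serre duality,
\[
\chi(\tilde X,\tilde L)=\chi(\ko_{\tilde S})=n\chi(\ko_S)\geq n\geq\tfrac12\tilde L^3.
\]
By Lemma~\ref{lem: ratio}, the Albanese variety $T$ of $\tilde X$ is an elliptic curve, and the fibres are K3 surfaces on which $\tilde L$ has degree two.

A generator of $G$ does not act on $T$ by a translation, since $H^1(\ko_{\tilde X})^G=H^1(\ko_X)=0$. So $G$ fixes a point of $T$ and preserves a fibre $\Phi$. Recall that $G$ acts freely on $\tilde S$. If $\Phi\subset\tilde S$, then $n$ divides both $\chi(\ko_\Phi)=2$ and $\chi(\Phi,\tilde L)=3$. Otherwise $n$ divides $\chi(\ko_{\Phi\cap\tilde S})=-1$. Both are impossible.
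\end{proof}

Consider the following property of a polarised scheme $(Y,L)$:
\begin{itemize}
\item[$(*)$] $R(Y,L)$ is generated in degree at most five, $4L$ is globally generated, and $mL$ is very ample for all $m\geq5$.
\end{itemize}

\begin{lem}\label{lem: lift}
Let $Y$ be a projective variety and $L$ an ample line bundle with $H^1(Y,aL)=0$ for all $a\in\IZ$. Let $Y'\in|L|$. If $(Y',L|_{Y'})$ satisfies $(*)$, then so does $(Y,L)$.
\end{lem}
\begin{proof}
Let $s$ be the equation of $Y'$. Then $R(Y,L)/(s)=R(Y',L)$, so $R(Y,L)$ is generated in degree at most five. For $a\geq4$, the section $s^a$ and lifts of sections from $Y'$ generate $aL$.

Let $m\geq5$ and let $\xi\subset Y$ have length two. We show that $H^0(Y,mL)\to H^0(\xi,mL)$ is surjective. If $\xi\subset Y'$, we lift sections from $Y'$.

If $\xi\cap Y'$ is a reduced point $p$, choose $\sigma\in H^0(Y,(m-1)L)$ without zeros on $\xi$. Then $s\sigma$ vanishes at $p$ but not on $\xi$. Together with a section not vanishing at $p$, it spans $H^0(\xi,mL)$.

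Finally let $\xi\subset Y\setminus Y'$. The coordinate ring of this affine variety is generated by the functions $u/s^a=us^{m-a}/s^m$ with $u\in H^0(Y,aL)$ and $a\leq5$. So $|mL|$ embeds $Y\setminus Y'$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: A}}
In case $(i)$, let $S\in|L|$ be general. By Lemma~\ref{lem: torsion}, Theorem~\ref{thm: B} applies to $S$. Together with Theorem~\ref{thm: known}, this shows that $(S,K_S)$ satisfies $(*)$. By Lemma~\ref{lem: lift}, so does $(X,L)$.

In case $(ii)$, use Proposition~\ref{prop: irregular} if $H^1(X,\ko_X)\neq0$. Otherwise $\chi(\ko_X)=c_1c_2/24=0$ gives $h^0(K_X)=1+h^2(\ko_X)>0$. Then $K_X\sim0$ and we are in case $(i)$.\qed

\section{A remark on Fano varieties}
Calabi--Yau threefolds occur as linear sections of Fano varieties of coindex four, where freeness and birationality were studied in \cite{Liu19,Liu20}. Theorem~\ref{thm: A} gives the optimal bound for very ampleness there too.

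\begin{cor}
Let $(Y,L)$ be either a Fano fourfold with Gorenstein canonical singularities and $L=-K_Y$, or a Fano manifold of dimension $n\geq4$ and index $n-3$ with $-K_Y=(n-3)L$. Then $mL$ is very ample for $m\geq5$, and $R(Y,L)$ is generated in degree at most five.
\end{cor}
\begin{proof}
There is a chain $Y=Y_n\supset\dots\supset Y_3$ of varieties with Gorenstein canonical singularities such that $Y_{i-1}\in|L|_{Y_i}|$ and $Y_3$ is a Calabi--Yau threefold. In the first case this is \cite[Theorem~5.2]{Kaw00}. In the second it follows from \cite[Theorem~1.1]{Floris13} and the bound $h^0(Y,L)\geq n-2$; see \cite{Liu19}. Kawamata--Viehweg vanishing and Serre duality give $H^1(Y_i,aL)=0$ for all $a\in\IZ$. We have shown that $(Y_3,L)$ satisfies $(*)$, so we conclude by applying Lemma~\ref{lem: lift} repeatedly.
\end{proof}

A general hypersurface of degree ten in $\IP(1^n,2,5)$ shows that five cannot be lowered in any dimension.

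\end{document}
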